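# A Cartan–Killing classification for unitary groups in finite von Neumann algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ando and Matsuzawa showed that every closed subgroup of the unitary group of a finite von Neumann algebra has a Lie algebra. We classify the square-integrable parts of these Lie algebras. Each is the sum of its centre and a direct integral of simple algebras. A simple one is either an exceptional compact Lie algebra or the special unitary Lie algebra of a real or complex semifinite factor. We deduce the complete list of non-abelian topologically simple closed subgroups that contain a non-constant rectifiable path.

## 1. Introduction

Throughout, $M$ is a von Neumann algebra with separable predual and a faithful normal tracial state $\tau$. The strong topology on $U(M)$ is given by the norm $\|\cdot\|_2$. We write $\mathfrak u(M)$ for the skew-adjoint operators affiliated with $M$, with the topology of convergence in measure (equivalently, strong resolvent convergence).

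**Previous results.** Ando and Matsuzawa [AM1] proved that for every closed subgroup $G\subset U(M)$,
$$\mathrm{Lie}(G)=\{x\in\mathfrak u(M): e^{tx}\in G\text{ for all }t\in\mathbb R\}$$
is a closed Lie subalgebra of $\mathfrak u(M)$. These groups are Popa's Polish groups of finite type [AM2]. Their Lie algebras have recently been used in control theory [GH].

For $M=M_n(\mathbb C)$, the next step of Lie theory is the Killing–Cartan classification. Its known Hilbert space extension is Schue's classification of separable simple $L^*$-algebras [S]; see also [dlH]. Schue's theory requires the bracket to be defined and jointly continuous on a whole Hilbert space. This fails already for a II$_1$ factor, and only type I algebras appear in his list. To our knowledge no classification was available without that assumption, even for Lie algebras of bounded elements of $M$.

**Definition.** A *tracial Lie algebra* is a real Lie algebra with an inner product, separable in the induced norm, such that each $\operatorname{ad}x$ is skew-symmetric and bounded. No bound uniform in $x$ is required.

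The completion is *simple* if it is non-abelian and has no non-trivial closed ad-invariant subspace. An *isomorphism* of completions is a surjective linear isometry that restricts to a Lie isomorphism between the ad-bounded elements (see §2).

**The classical examples.** Let $N$ be a von Neumann algebra with separable predual, a faithful normal semifinite trace $\mathrm{Tr}$, and a trace-preserving involutive $*$-antiautomorphism $\beta$. Put $R=\{x\in N:\beta(x)=x^*\}$. We call $R$ a *real semifinite factor* if it has no non-trivial central projections. Its centre is then $\mathbb R$ or $\mathbb C$. In the second case $R$ is an ordinary complex factor, regarded as a real algebra. Put
$$\mathfrak{su}(R)=\{x\in L^2(R):x^*=-x,\ x\text{ is orthogonal to the central elements of }L^2(R)\}.$$
This is the completion of the tracial Lie algebra $\mathfrak{su}(R)\cap R$. The matrix algebras over $\mathbb R,\mathbb C,\mathbb H$ give the classical compact Lie algebras.

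Let $\Gamma(R)$ be the identity component of $\{u\in U(R):u-1\in L^2(R)\}$ for the metric $\|u-v\|_2$. Let $P\Gamma(R)$ be its quotient by its centre. In type II$_1$ this is the projective unitary group of $R$.

**Theorem A.** *The completion of a tracial Lie algebra is the orthogonal sum of its centre and a direct integral of simple ones. Every simple one is isomorphic either to a compact Lie algebra of type $G_2,F_4,E_6,E_7,E_8$, or to $\mathfrak{su}(R)$ for a real semifinite factor $R$.*

**Theorem B.** *Let $\mathfrak g$ be any closed Lie subalgebra of $\mathfrak u(M)$, and put $\mathfrak h=\mathfrak g\cap L^2(M)$.*

1. *With the commutator bracket, $\mathfrak h$ is the completion of a tracial Lie algebra. So Theorem A describes it.*
2. *If $G$ is the closed group generated by $\exp\mathfrak h$, then $\mathrm{Lie}(G)\cap L^2(M)=\mathfrak h\oplus\mathfrak z$, where $\mathfrak z$ commutes with $G$.*

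**Theorem C.** *Let $G\subset U(M)$ be a closed, non-abelian, topologically simple subgroup that contains a non-constant path of finite $\|\cdot\|_2$-length. Then, as a topological group, $G$ is either a centre-free compact connected simple Lie group, or $P\Gamma(R)$ for a real semifinite factor $R$ of type* I$_\infty$, II$_1$ *or* II$_\infty$. *Conversely, all these groups occur for suitable $M$.*

Rectifiability cannot be weakened to $\frac12$-Hölder continuity. The full group of an ergodic countable measure-preserving equivalence relation on a non-atomic probability space is a simple closed subgroup of the unitary group of the associated factor (see [K]). Involutions with growing supports give $\frac12$-Hölder paths in it. But it has no non-trivial one-parameter subgroup, because $\operatorname{supp}T^n\subset\operatorname{supp}T$.

Our results say nothing about closed Lie algebras that have no non-zero square-integrable element for any choice of $\tau$.

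**Method.** We produce $\mathfrak{sl}_2$-triples from the top of the spectrum of an adjoint operator. Each triple carries a Jordan operator algebra. Outside Schue's case, we show that a maximal family of triples exhausts the Lie algebra, and we build $R$ from these Jordan algebras.

The use of elements with $(\operatorname{ad}y)^3=0$ goes back to Kostrikin, Benkart and Zelmanov. The passage between Jordan and Lie algebras is due to Tits, Kantor and Koecher. See [FL] for both. The weight computations in §6 are in the spirit of $BC$-graded Lie algebras [ABG].

## 2. Bounded elements and reduction to the simple case

Let $\mathfrak a$ be a tracial Lie algebra and $H$ its complexified completion, with inner product linear in the first variable. Let $*$ be the conjugate-linear isometry equal to $-1$ on $\mathfrak a$.

For $\xi\in H$ and $y\in\mathfrak a_{\mathbb C}$ put $[\xi,y]=-(\operatorname{ad}y)\xi$. Call $\xi$ *bounded* if $y\mapsto[\xi,y]$ extends to a bounded operator $\operatorname{ad}\xi$ on $H$. Let $B$ be the set of bounded elements, and put $\|\xi\|_\infty=\|\operatorname{ad}\xi\|$.

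Antisymmetry and the identities
$$(\operatorname{ad}x)^*=\operatorname{ad}x^*,\qquad [x,y]^*=[y^*,x^*],\qquad \langle[x,y^*],z\rangle=\langle x,[z,y]\rangle\tag{2.1}$$
extend from $\mathfrak a_{\mathbb C}$ to $B$ by continuity, one variable at a time.

The same holds for the Jacobi identity $[[\xi,y],z]=[\xi,[y,z]]-[y,[\xi,z]]$. It is valid for $\xi\in H$ and $y,z\in\mathfrak a_{\mathbb C}$, which gives $[B,\mathfrak a_{\mathbb C}]\subset B$. For $\xi\in B$ both sides are then continuous in $y$.

Thus $B$ is a Lie $*$-algebra. By (2.1), any dense Lie $*$-subalgebra of $B$ defines the same bounded elements. We use two further facts.

**(B1)** If $x_n\to x$ in $H$ and $\|x_n\|_\infty\le C$, then $x\in B$, $\|x\|_\infty\le C$, and $\operatorname{ad}x_n\to\operatorname{ad}x$ strongly. Hence $B$ is a Banach Lie algebra for $\|\cdot\|+\|\cdot\|_\infty$. For $x=-x^*\in B$, the unitary $\exp\operatorname{ad}x$ is a $*$-automorphism of $B$ preserving $\|\cdot\|_\infty$. We call products of such automorphisms *inner*.

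**(B2)** Let $k=k^*\in B$, and let $H(I)$ be the spectral subspace of $\operatorname{ad}k$ for a compact interval $I$. Averaging the automorphisms $e^{it\operatorname{ad}k}$ shows that $\varphi(\operatorname{ad}k)B\subset B$ for $\varphi\in C_c^\infty(\mathbb R)$. The usual addition rule for spectral subspaces gives $[y,H(I')]\subset H(I+I')$ for $y\in B\cap H(I)$.

**Proposition 2.1.** *$H$ is the sum of its centre and a direct integral of simple completions, with bracket and involution computed fibrewise. If the centre is zero, all closed ideals are $*$-invariant.*

*Proof.* The centre is the joint kernel of $\operatorname{ad}B$, and its orthogonal complement is the closed span of $[B,B]$. So we may assume that the centre is zero.

Let $\mathcal C$ be the commutant of $\operatorname{ad}B$. For $c\in\mathcal C$ and $x,y\in B$ we have $[cx,y]=c[x,y]$. So $cx\in B$ and $\operatorname{ad}(cx)=c\operatorname{ad}x$. Taking adjoints gives $(cx)^*=c^*x^*$, which proves the last assertion. Also $cc'[x,y]=[cx,c'y]=c'c[x,y]$, so $\mathcal C$ is abelian.

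Disintegrate $H=\int^\oplus H_\omega$ over $\mathcal C$. The involution and the operators $\operatorname{ad}x$ decompose. Choose a countable dense Lie $*$-subalgebra $\mathfrak b\subset B$ over $\mathbb Q(i)$ such that $\operatorname{ad}\mathfrak b$ generates $\mathcal C'$.

Off a null set, the vectors $x(\omega)$, $x\in\mathfrak b$, are dense in $H_\omega$, and
$$(\operatorname{ad}x)(\omega)\,y(\omega)=[x,y](\omega)=-(\operatorname{ad}y)(\omega)\,x(\omega).$$
This makes their complex span the complexification of a tracial Lie algebra. Since the diagonal algebra is the whole commutant, almost every fibre is irreducible. Almost every fibre is non-abelian, since the centre is zero. ∎

**In §§3–6, $H$ is simple.**

## 3. Tripotents

Put $\{a,b,c\}=\frac12[[a,b^*],c]$. A *tripotent* is a non-zero $e\in B$ with $(\operatorname{ad}e)^3=0$ and $\{e,e,e\}=e$. Then $e$, $h_e=[e,e^*]$, $e^*$ form an $\mathfrak{sl}_2$-triple, and $\|h_e\|^2=2\|e\|^2$ by (2.1).

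We recall Kostrikin's identities. Let $Y=\operatorname{ad}y$ satisfy $Y^3=0$. For $x\in B$ put $X=\operatorname{ad}x$ and
$$Z=\operatorname{ad}(Y^2x)=Y^2X-2YXY+XY^2.$$
Define $X',Z'$ similarly from $x'$. The relation $\operatorname{ad}(Y^3x)=0$ says $Y^2XY=YXY^2$. Hence $Y^2XY^2=0$, and expansion gives
$$ZY=YZ=-Y^2XY,\qquad ZY^2=0,\qquad ZZ'=Y^2XX'Y^2.\tag{3.1}$$

**Lemma 3.1.** *Let $0\ne y\in B$ satisfy $(\operatorname{ad}y)^3=0$. Put $T=\frac12\operatorname{ad}[y,y^*]$ and $y_n=T^ny$. Then $y_n\in(\operatorname{ad}y)^2B$ for $n\ge1$, and the closed span of these elements contains a tripotent.*

*Proof.* Let $V=\mathbb Cy+Y^2B$. By (3.1), $[V,V]=0$ and $[V,[V,B]]\subset Y^2B$. This gives the first assertion. Together with the Jacobi identity, it shows that $V$ is a Hermitian Jordan triple system. Such systems are power associative [C, §1.2]:
$$\{y_l,y_m,y_n\}=y_{l+m+n+1}.\tag{3.2}$$

For a real polynomial $p$, the element $m=\frac14([p(T)y,y^*]+[y,(p(T)y)^*])$ is self-adjoint. By (3.2), $\operatorname{ad}m$ agrees with $Tp(T)$ on the cyclic subspace of $y$. So
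$$\sin(Tp(T))y=\tfrac1{2i}\big(e^{i\operatorname{ad}m}y-e^{-i\operatorname{ad}m}y\big)$$
has $\|\cdot\|_\infty$-norm at most $\|y\|_\infty$.

Let $\nu$ be the spectral measure of $T$ at $y$. The polynomials $tp(t)$ are dense among the real functions in $L^2(\nu)$ that vanish at $0$. Approximating $\arcsin\varphi$ and using (B1), we get $\varphi(T)y\in B$ for every real Borel function $\varphi$ with $|\varphi|\le1$ and $\varphi(0)=0$. By scaling, this holds for all bounded such $\varphi$. By separate continuity, (3.2) extends to these functions:
$$\{\varphi_1(T)y,\varphi_2(T)y,\varphi_3(T)y\}=T\,(\varphi_1\varphi_2\varphi_3)(T)y.$$

We have $\langle Ty,y\rangle=\frac12\|[y,y^*]\|^2>0$, since otherwise $\operatorname{ad}y$ would be normal and nilpotent. So $\nu((\delta,\infty))>0$ for some $\delta>0$. Take $\varphi(t)=t^{-1/2}1_{(\delta,\infty)}(t)$ and $e=\varphi(T)y$. Then $e\ne0$ lies in the required closed span, and $\{e,e,e\}=e$. Separate continuity gives $[e,[e,B]]\subset\overline V$ and $[e,\overline V]=0$. Hence $(\operatorname{ad}e)^3=0$. ∎

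**Lemma 3.2.** *For every non-zero $k=k^*\in B$ there is a tripotent $e$ with $\|k\|_\infty\|e\|\le2\sqrt2\,\|k\|$.*

*Proof.* Let $\lambda=\|k\|_\infty$. The spectrum of $\operatorname{ad}k$ is symmetric, since $\operatorname{ad}k$ anticommutes with $*$. By (B2) there is a non-zero $y\in B\cap H([3\lambda/4,\lambda])$. It satisfies $(\operatorname{ad}y)^3=0$ and $(\operatorname{ad}y)^2H\subset H([\lambda/2,\lambda])$.

Lemma 3.1 gives a tripotent $e\in H([\lambda/2,\lambda])$. Then
$$\tfrac\lambda2\|e\|^2\le\langle e,[k,e]\rangle=\langle h_e,k\rangle\le\sqrt2\,\|e\|\|k\|.\qquad∎$$

## 4. The Jordan algebra of a tripotent

Fix a tripotent $e$ and put $f=e^*$. The triple integrates to a unitary representation of $SU(2)$ on $H$ whose irreducible components have dimension at most 3. So $H=\bigoplus_{j=-2}^2H_j(e)$, where $H_j(e)$ is the $j$-eigenspace of $\operatorname{ad}h_e$. The subspaces $B_j(e)=B\cap H_j(e)$ are dense in $H_j(e)$ and grade $B$. In this section we often omit $e$.

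Put $\sigma(\xi)=-\exp(\frac\pi2\operatorname{ad}(e-f))\xi^*$. This is an antiunitary Lie automorphism fixing $e$ and $f$. The two- and three-dimensional representations of $\mathfrak{sl}_2$ give
$$x^*=-[f,\sigma x],\quad\sigma^2x=-x\quad(x\in H_1),\tag{4.1}$$
$$\sigma a=\{e,a,e\},\quad a^*=-\tfrac12(\operatorname{ad}f)^2\sigma a,\quad\sigma^2a=a\quad(a\in H_2).\tag{4.2}$$

The space $B_2$ is a Hermitian Jordan triple system in which $\{e,e,a\}=a$. It is therefore a Jordan algebra with product $a\circ b=\{a,e,b\}$, unit $e$ and involution $\sigma$, and [C, §1.2]
$$\{a,b,c\}=(a\circ\sigma b)\circ c+(c\circ\sigma b)\circ a-(a\circ c)\circ\sigma b.\tag{4.3}$$
Let $J(e)=\{a\in B_2:\sigma a=a\}$. For $a\in B_2$ put
$$\ell(a)=[a,f],\qquad L_a=\tfrac12\operatorname{ad}\ell(a)|_{H_2},\qquad\pi(a)=\operatorname{ad}\ell(a)|_{H_1}.$$
Thus $L_ab=a\circ b$.

Let $a\in J(e)$. By (4.2), $\ell(a)^*=[e,a^*]=\ell(a)$. Also
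$$\ell(a^2)=\tfrac12[f,[[f,a],a]]=\tfrac12[(\operatorname{ad}f)^2a,a]=[a,a^*].$$
Hence
$$2L_{a^2}=\operatorname{ad}a\,(\operatorname{ad}a)^*|_{H_2}\ge0.\tag{4.4}$$
On $H_1$ we have $\pi(a)=\operatorname{ad}a\operatorname{ad}f$, and on $H_{-1}$ we have $\operatorname{ad}f\operatorname{ad}e=1$. So for all $a,b\in B_2$,
$$\pi(a)\pi(b)^*=\operatorname{ad}a\,(\operatorname{ad}b)^*|_{H_1}=\operatorname{ad}[a,b^*]|_{H_1}.\tag{4.5}$$
In particular $\pi(a^2)=\pi(a)^2$ for $a\in J(e)$.

A JBW-algebra is a monotone complete JB-algebra with a separating set of normal states.

**Lemma 4.1.** *$J(e)$ is a JBW-algebra, and $\pi$ is a normal Jordan homomorphism. The functional $t(a)=\langle a,e\rangle$ is a faithful normal finite trace with $t(a\circ b)=\langle a,b\rangle$.*

*Proof.* Declare $a\ge0$ when $L_a\ge0$. Since $L_ae=a$, this makes $J(e)$ an order unit space with norm $\|L_a\|$.

Suppose $\|L_a\|\le1$. Choose real polynomials $p_n$ converging uniformly to $\sqrt{1-s^2}$ on $[-1,1]$. Then $p_n(a)^2=p_n(L_a)^2e\to e-a^2$ in $H$. For $x\in B_1$ or $x\in B_2$, the functional $b\mapsto\langle[\ell(b),x],x\rangle$ is continuous on $H_2$ and non-negative on squares. It is therefore non-negative at $e-a^2$. We obtain
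$$0\le L_{a^2}\le1,\qquad\pi(a^2)\le1.$$

By (4.4) and (4.5), $\operatorname{ad}a$ has norm at most $\sqrt2$ on $H_0$ and at most $1$ on $H_{-1}$. For $\xi\in H_{-2}$ we have $\|[a,\xi]\|=\|[a^*,\xi^*]\|\le\sqrt2\|\xi\|$. Thus in general
$$\|a\|_\infty\le\sqrt2\,\|L_a\|,\qquad\|a\|\le\|e\|\,\|L_a\|.$$
So $J(e)$ is complete. A complete order unit space with a unital Jordan product such that $-1\le a\le1$ implies $0\le a^2\le1$ is a JB-algebra [HS, 3.1.6].

If $(a_i)$ is a bounded increasing net, then $L_{a_i}$ converges strongly, so $a_i=L_{a_i}e$ converges in $H$ to some $a$. By (B1), $a\in J(e)$, and $L_{a_i}\to L_a$ and $\pi(a_i)\to\pi(a)$ strongly. Hence $a=\sup a_i$. It follows that $\pi$ and the vector functionals of $L$ are normal. The assertions about $t$ follow from $L_a^*=L_a$. ∎

Call a family $(e_i)$ of tripotents *orthogonal* if their $\mathfrak{sl}_2$-triples commute and, for every finite subfamily, the joint eigenvalues $(\lambda_i)$ of the operators $\operatorname{ad}h_{e_i}$ satisfy $\sum|\lambda_i|\le2$.

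Such a family is countable, since its members are orthogonal vectors. Its finite sums are tripotents. The space $H$ is the sum of weight spaces $H_\lambda$ with
$$\lambda\in\{0,\ \pm\varepsilon_i,\ \pm2\varepsilon_i,\ \pm\varepsilon_i\pm\varepsilon_j\}.$$
For any commuting $\mathfrak{sl}_2$-triples, the set of weights that occur is invariant under changes of sign.

Every non-zero projection $p\in J(e)$ is a tripotent with $h_p=\ell(p)$. If $q=e-p\ne0$, then $[q^*,p]=0$ by (4.4). Since $h_p+h_q=h_e$, sign invariance shows that $(p,q)$ is an orthogonal family. For the same reason, $e$ may be replaced by $p,q$ in any orthogonal family. Moreover $J(p)=\{a\in J(e):p\circ a=a\}$.

**Lemma 4.2.** *$J(e)$ is a factor.*

*Proof.* Suppose $p\ne0,e$ is a central projection, and put $q=e-p$. Then $L_p$ does not have the eigenvalue $\frac12$. So the weight $(1,1)$ of the pair $(p,q)$ does not occur, and neither do $\pm(1,-1)$. Hence $B_0(e)$ commutes with $h_p$ and preserves $B_2(p)$.

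By the Poincaré–Birkhoff–Witt theorem, the ideal generated by $B_2(p)$ has degree-2 part $B_2(p)$. This ideal is therefore orthogonal to $q$, contradicting simplicity. ∎

## 5. The atomic case

Suppose that some $J(e)$ has a minimal projection. Renaming that projection $e$, we have $H_2(e)=\mathbb Ce$. Thus
$$(\operatorname{ad}e)^2\xi=-2\|e\|^{-2}\langle\xi,e^*\rangle e\qquad(\xi\in H).$$

Let $c$ be any tripotent. The inner conjugates of $e$ span a dense subspace, by simplicity. After conjugating $e$, we may assume that $y=(\operatorname{ad}c)^2e\ne0$. By (3.1),
$$(\operatorname{ad}y)^2\xi=(\operatorname{ad}c)^2(\operatorname{ad}e)^2(\operatorname{ad}c)^2\xi=-2\|e\|^{-2}\langle\xi,y^*\rangle y.$$
Taking $\xi=y^*$ and using (2.1) gives $\|[y,y^*]\|=\sqrt2\,\|y\|^2/\|e\|$. Since $y\in H_2(c)$,
$$2\|y\|^2=\langle[y,y^*],h_c\rangle\le2\|y\|^2\|c\|/\|e\|.$$
So every tripotent has norm at least $\|e\|$. Lemma 3.2 now gives $\|x\|_\infty\le C\|x\|$ on $B$. Hence $B=H$, and $H$ is a separable simple $L^*$-algebra.

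If $H$ is finite-dimensional, its skew-adjoint part is a compact simple Lie algebra. Otherwise we apply Schue's theorem [S]. Up to rescaling the inner product, $H$ is $*$-isomorphic to one of three algebras: all Hilbert–Schmidt operators on $\ell^2$, or those that are skew for the standard symmetric form, or those that are skew for the standard symplectic form. The skew-adjoint parts are $\mathfrak{su}(\mathcal B(\ell^2_{\mathbb K}))$ for $\mathbb K=\mathbb C,\mathbb R,\mathbb H$. This proves Theorem A in the atomic case.

## 6. The continuous case

Assume now that no $J(e)$ has a minimal projection. We use two facts about a JBW factor $J$ without minimal projections.

**(J1)** Its unit is the sum of two projections exchanged by a symmetry of $J$ [HS, 5.2.14].

**(J2)** There is a von Neumann algebra $W^*(J)$, generated by $J$, with an involutive $*$-antiautomorphism $\alpha$ whose self-adjoint fixed points are exactly $J$. Every normal Jordan homomorphism from $J$ into the self-adjoint part of a von Neumann algebra extends to a normal $*$-homomorphism of $W^*(J)$ [HS, 7.1.9, 7.2.7, §7.3].

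We write $\sharp$ for the adjoint in $W^*(J)$, to distinguish it from the involution of $H$.

### 6.1. The coordinate algebra

Let $(e_i)_{i\ge1}$ be a finite or infinite orthogonal family. Put
$$E_n=e_1+\dots+e_n,\qquad J_n=J(E_n),\qquad N_n=W^*(J_n).$$
Then $J_n$ is a corner of $J_{n+1}$, and the maps $t$ and $\ell$ are compatible with this inclusion.

**Lemma 6.1.** *The algebra $N_n$ is generated algebraically by $J_n$. It is of type* II$_1$, *with faithful normal trace $\mathrm{tr}(b)=t(\frac12(b+\alpha b))$. The inclusion $J_n\subset J_{n+1}$ identifies $N_n$ with $E_nN_{n+1}E_n$, compatibly with $\alpha$ and $\mathrm{tr}$.*

*Proof.* By (J1), write $E_n=p+q$ with $q=sps$ for a symmetry $s\in J_n$. Each $b\in pN_nq$ equals $p(b+\alpha b)$, and $pN_np=(pN_nq)s$. The other two corners are treated likewise. This proves the first assertion.

The functional $\mathrm{tr}$ is positive, faithful and normal. It is invariant under conjugation by the symmetries of $J_n$, because $t$ is. These symmetries generate $N_n$, so $\mathrm{tr}$ is a trace. Repeated halving writes the unit as a sum of $2^k$ equivalent projections for every $k$. So $N_n$ has no type I summand.

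The homomorphism $N_n\to E_nN_{n+1}E_n$ given by (J2) commutes with $\alpha$. It therefore preserves the trace and is injective. The self-adjoint $\alpha$-fixed elements of its target form $J_n$. So the argument of the first paragraph, applied to the target, proves surjectivity. ∎

Put $\mathcal A=\bigcup N_n$ and $\mathcal J=\bigcup(J_n+iJ_n)$. We regard $\mathcal J$ as a subspace of both $\mathcal A$ and $B$.

From now on, $H_j$ is the sum of the weight spaces $H_\lambda$ with $\sum\lambda_i=j$. The projections onto $H_\lambda$ and $H_j$ are strong limits of averages of inner automorphisms multiplied by unimodular scalars. By (B1) they preserve $B$. Write $B_\lambda=B\cap H_\lambda$ and $B_j=B\cap H_j$. The space $\mathcal J$ is dense in $H_2$.

Let $S\subset H_0$ be the closed span of the elements $[a,b^*]$ with $a,b\in\mathcal J$. By $\mathfrak{sl}_2$-theory,
$$B_{\varepsilon_j-\varepsilon_i}=[B_{\varepsilon_i+\varepsilon_j},e_i^*]\subset S\qquad(i\ne j).\tag{6.1}$$
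Also
$$H_0=\overline{S+\operatorname{span}[B_1,B_{-1}]}.\tag{6.2}$$
Indeed, by (2.1) the orthogonal complement in $H_0$ consists of the vectors commuting with every $B_j$, $j\ne0$. These form a proper closed ideal, which is zero.

Now $H_1=\bigoplus_iH_{\varepsilon_i}$. For $a\in J_n$, the operator $\operatorname{ad}\ell(a)$ preserves $\bigoplus_{i\le n}H_{\varepsilon_i}\subset H_1(E_n)$ and kills $H_{\varepsilon_j}$ for $j>n$. By Lemma 4.1 and (J2), these operators extend to a $*$-representation $\pi$ of $\mathcal A$ on $H_1$, normal on each $N_n$. The operator $\pi(e_i)$ is the projection onto $H_{\varepsilon_i}$. By Lemma 6.1, $\pi(\mathcal A)B_1\subset B_1$.

The maps $\sigma$ of the tripotents $E_n$, $n\ge i$, agree on $H_{\varepsilon_i}$ and preserve it. They define an antiunitary $\sigma$ on $H_1$ that commutes with each $\pi(J_n)$ and satisfies $\sigma^2=-1$. Hence
$$\sigma\pi(b)\sigma^{-1}=\pi(\bar b),\qquad\text{where }\bar b=\alpha(b)^\sharp.$$
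For $a,b\in\mathcal J$ and $x,y\in B_1$, formulas (4.1), (4.5) and (2.1) give
$$[a,y^*]=-\pi(a)\sigma y,\qquad[[a,b^*],y]=\pi(ab^\sharp)y,\tag{6.3}$$
$$\langle[x,y^*],[a,b^*]\rangle=\langle x,\pi(ab^\sharp)y\rangle.\tag{6.4}$$

### 6.2. Exhaustion

**Proposition 6.2.** *If the orthogonal family is maximal, then $H_1=0$.*

*Proof.* Suppose some $H_{\varepsilon_i}$ is non-zero. Halve $e_i$ by (J1); the refined family is still maximal. After renumbering, $e_1$ and $e_2$ are exchanged by a symmetry $s\in J_2$, and $W=H_{\varepsilon_1}\ne0$. We shall construct a tripotent that extends the family.

*Step 1: four orthogonal modules.* Choose $0\ne x_0\in B\cap W$. For $b\in N_1$, put $a=(b^\sharp b+\alpha(b^\sharp b))^{1/2}\in J_1$. Since $\|\ell(a)\|=\sqrt2\|a\|$,
$$\|\pi(b)x_0\|\le\|\pi(a)x_0\|\le\|x_0\|_\infty\|\ell(a)\|=2\|x_0\|_\infty\,\mathrm{tr}(b^\sharp b)^{1/2}.$$
The same bound holds for $\sigma x_0$. So
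$$A(b_1,b_2)=\pi(b_1)x_0+\pi(b_2)\sigma x_0$$
defines a bounded left $N_1$-module map $A:L^2(N_1)^2\to W$. We have $\sigma A(b_1,b_2)=A(-\bar b_2,\bar b_1)$, so $\sigma$ commutes with $AA^*$.

Choose $\delta>0$ such that $r_0=1_{[\delta,\infty)}(AA^*)\ne0$. Let $Q=r_0\pi(N_1)'r_0$, where the commutant is taken on $W$. This is a von Neumann algebra of type II, normalized by $\sigma$.

Every $q\in Q$ preserves $\mathcal M=A(N_1\oplus N_1)\subset B$. Indeed $qA=Am$, where $m=A^*(AA^*)^{-1}r_0qA$ is a bounded module map of $L^2(N_1)^2$. Such a map is a matrix of right multiplications by elements of $N_1$.

There is a non-zero self-adjoint $q\in Q$ with $\sigma q\sigma^{-1}=-q$. Otherwise $\sigma$ would commute with every self-adjoint element of $Q$. Applying this to $i[q_1,q_2]$ would show that $Q$ is abelian.

The positive spectral projection $r$ of $q$ is non-zero and orthogonal to $\sigma r\sigma^{-1}$. Choose a non-zero partial isometry $v\in rQr$ with $v^*v\perp vv^*$. Since $\overline{\mathcal M}\supset r_0W$, we can choose $0\ne x\in v^*v\mathcal M$. Put $y=vx$.

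Then $x,y\in B\cap W$, and the $N_1$-modules generated by $x,y,\sigma x,\sigma y$ are mutually orthogonal. As $e_1\mathcal Ae_1=N_1$, the $\mathcal A$-modules they generate are also mutually orthogonal. In particular, the spaces
$$X=\overline{\pi(\mathcal A)x+\pi(\mathcal A)\sigma y},\qquad X'=\overline{\pi(\mathcal A)y+\pi(\mathcal A)\sigma x}$$
are orthogonal.

*Step 2: the action of $k=[x,y^*]$.* By (6.4), $k$ and $k^*=[y,x^*]$ are orthogonal to $S$. By (2.1) both commute with $H_2$, and hence with $H_{-2}$ and $S$. In particular $\kappa=\operatorname{ad}k|_{H_1}$ commutes with $\pi(\mathcal A)$.

For $z\in B_{\varepsilon_j}$ with $j\ne1$, the Jacobi identity gives
$$[k,z]=[[x,z],y^*]+[x,[y^*,z]].\tag{6.5}$$
Here $[x,z]\in\mathcal J$, so the first term lies in $\pi(\mathcal A)\sigma y$ by (6.3). The second lies in $\pi(\mathcal A)x$ by (6.1) and (6.3). Since $W=\pi(s)H_{\varepsilon_2}$, it follows that $\kappa H_1\subset X$.

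In the same way $\kappa^*H_1\subset X'$. Therefore $\kappa^2=0$.

*Step 3: $k\ne0$.* Put $x'=\pi(s)x$ and $y'=\pi(s)y$. The elements $[x',x^*]$ and $[y',y^*]$ lie in $S$ by (6.1). By (6.4),
$$\langle[y',y^*],[a,b^*]\rangle=\langle y,\pi(e_1sab^\sharp e_1)y\rangle.$$
This number is unchanged when $y$ is replaced by $x$, because $v$ commutes with $\pi(N_1)$ and $v^*vx=x$. Hence $[y',y^*]=[x',x^*]$. This element is non-zero, since $\langle[x',x^*],\ell(s)\rangle=\|x'\|^2=\|x\|^2$.

Take $z=y'$ in (6.5). The first term is orthogonal to $x'$, so
$$\langle[k,y'],x'\rangle=\langle[y^*,y'],[x^*,x']\rangle>0.$$

*Step 4: a new tripotent.* The operator $\operatorname{ad}k$ vanishes on $H_{\pm2}$ and $S$. It has square zero on $H_1$ and, by applying $*$, on $H_{-1}$. By (6.2) and the Leibniz rule, $(\operatorname{ad}k)^3=0$.

Lemma 3.1 gives a tripotent $c$ in the closed span of the elements $k_n=(\frac12\operatorname{ad}[k,k^*])^nk$. Each $k_n$ commutes with $H_{\pm2}$. Since $\kappa^2=0$, it acts on $H_1$ as $(\kappa\kappa^*)^n\kappa$. Testing on bounded vectors and passing to the limit, we find that $c$ commutes with $H_{\pm2}$, and that $[c,H_1]\subset X$ and $[c^*,H_1]\subset X'$.

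So the triple of $c$ commutes with the triples of the $e_i$, and $(\operatorname{ad}c)^2=0$ on $H_{\pm1}$. Let $\mu$ be an eigenvalue of $\operatorname{ad}h_c$ on $H_\lambda$.

- If $\sum|\lambda_i|=2$, then $H_\lambda$ lies in $H_{\pm2}$ or in $S$, so $\mu=0$.
- If $\sum|\lambda_i|=1$, then $|\mu|\le1$.
- If $\lambda=0$, then $|\mu|\le2$.

Thus $c$ extends the orthogonal family, a contradiction. ∎

### 6.3. End of the proof of Theorem A

By Lemma 3.2 and Zorn's lemma there is a non-empty maximal orthogonal family. By Proposition 6.2 and (6.2),
$$\mathfrak t=\mathcal J\oplus\operatorname{span}[\mathcal J,\mathcal J^*]\oplus\mathcal J^*$$
is a dense Lie $*$-subalgebra of $B$.

With its trace, $\mathcal A$ is a Hilbert algebra. Let $N$ be the associated semifinite von Neumann algebra. The map $\alpha$ extends to $N$, we have $E_n\uparrow1$, and $\mathcal J$ is dense in the $\alpha$-fixed part of $L^2(N)$. Give $M_2(N)$ the unnormalized trace and the antiautomorphism
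$$\beta\begin{pmatrix}a&b\\c&d\end{pmatrix}=\begin{pmatrix}\alpha d&-\alpha b\\-\alpha c&\alpha a\end{pmatrix}.$$
Let $R=\{\xi\in M_2(N):\beta\xi=\xi^*\}$. The skew-adjoint part of $L^2(R)$ has complexification $\mathcal L=\{\xi\in L^2(M_2(N)):\beta\xi=-\xi\}$.

Define $\Phi:\mathfrak t\to\mathcal L$ by
$$\Phi(a)=\begin{pmatrix}0&a\\0&0\end{pmatrix},\qquad\Phi(a^*)=\Phi(a)^*,\qquad\Phi([a,b^*])=[\Phi(a),\Phi(b)^*]\qquad(a,b\in\mathcal J).$$
On $\mathcal J$ this map is isometric by Lemma 4.1. It preserves triple products, because (4.3) reads $\{a,b,c\}=\frac12(ab^\sharp c+cb^\sharp a)$ in $\mathcal A$. The identity
$$\langle[a,b^*],[c,d^*]\rangle=2\langle a,\{c,d,b\}\rangle$$
holds both in $B$ and in the matrix model. So $\Phi$ is well defined and isometric on $\mathfrak t$. By the Jacobi identity it is a Lie $*$-homomorphism.

A vector of $\mathcal L$ orthogonal to $\Phi(\mathfrak t)$ has the form $\operatorname{diag}(d,-\alpha d)$. By (2.1) it satisfies $db+b\,\alpha(d)=0$ for all $b\in\mathcal J$. Taking $b=E_n\uparrow1$ gives $\alpha d=-d$. Then $d$ commutes with $\mathcal J$, so the vector is central. Conversely, central vectors are orthogonal to $\Phi(\mathfrak t)$.

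Hence $\Phi$ extends to an isomorphism of $H$ onto $\mathfrak{su}(R)_{\mathbb C}$. A central projection $z\ne0,1$ of $R$ would split this into two closed ideals, containing $z\Phi(E_n)$ and $(1-z)\Phi(E_n)$ respectively. Both would be non-zero. So $R$ is a real factor, and Theorem A is proved. ∎

## 7. Proof of Theorem B

The affiliated operators form a topological $*$-algebra for convergence in measure [AM1]. If two skew-adjoint elements commute in this algebra, so do their resolvents, and hence their unitary groups. The space $\mathfrak h$ is closed in $L^2(M)$.

*Invariance.* Let $x\in\mathfrak g$ and $y\in\mathfrak h$, and put $s_n=\sum_{j\le n}(\operatorname{ad}x)^jy/j!\in\mathfrak g$. If $p$ is a spectral projection of $x$ with $xp$ bounded, then $ps_np\to pe^xye^{-x}p$ in $L^2$. For any affiliated $z$, the support of $z-pzp$ has trace at most $2\tau(1-p)$. Letting $p\uparrow1$, we get $s_n\to e^xye^{-x}$ in measure. So $e^xye^{-x}\in\mathfrak h$. In particular $\mathfrak h$ is invariant under conjugation by $G$.

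*Bounded elements.* Let $\mathfrak a$ be the set of $x\in\mathfrak h$ for which there is a constant $C$ with $\|[x,y]\|_2\le C\|y\|_2$ for all $y\in\mathfrak h$. By the Jacobi identity, $\mathfrak a$ is a Lie algebra.

For $x\in\mathfrak a$, the quotients $t^{-1}(e^{tx}ye^{-tx}-y)$ converge in measure to $[x,y]$. So the generator of the orthogonal group $\operatorname{Ad}e^{tx}$ on $\mathfrak h$ agrees on its domain with the bounded operator $\operatorname{ad}x$. Hence $\operatorname{ad}x$ is skew-symmetric and $\operatorname{Ad}e^x=\exp\operatorname{ad}x$. Thus $\mathfrak a$ is a tracial Lie algebra.

*Density.* Let $\mathfrak k\subset\mathfrak h$ be any closed $G$-invariant subspace. Let $P$ be the orthogonal projection onto $\mathfrak k$ from the skew-adjoint part of $L^2(M)$. For $y\in\mathfrak h$ and skew-adjoint $a\in M$,
$$e^{ty}(Pa)e^{-ty}=P(e^{ty}ae^{-ty}).$$
Differentiate the left side in measure and the right side in $L^2$. This gives
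$$[y,Pa]=P[y,a]\in\mathfrak k,\qquad\|[y,Pa]\|_2\le2\|a\|\,\|y\|_2.\tag{7.1}$$
So $Pa\in\mathfrak a$. Taking $\mathfrak k=\mathfrak h$ shows that $\mathfrak a$ is dense in $\mathfrak h$, which proves (1). By continuity in measure, $\mathfrak a$ is exactly the set of bounded elements of $\mathfrak h$ in the sense of §2.

*Integration.* Let $P'$ be the projection onto $\mathfrak k'=\mathfrak h\ominus\mathfrak k$. By (7.1), $[Pa,P'a']\in\mathfrak k\cap\mathfrak k'=0$. By continuity,
$$[\mathfrak k,\ \mathfrak h\ominus\mathfrak k]=0.\tag{7.2}$$
Apply this with $\mathrm{Lie}(G)\cap L^2(M)$ in place of $\mathfrak h$, and $\mathfrak h$ in place of $\mathfrak k$. The orthogonal complement $\mathfrak z$ of $\mathfrak h$ commutes with $\mathfrak h$, and hence with $G$. This proves (2). ∎

## 8. Proof of Theorem C

### 8.1. The Lie algebra is simple

Parametrize the path $\gamma$ by arc length. A Lipschitz path in a Hilbert space is the integral of its derivative, so $x=\gamma(t)^*\gamma'(t)\in L^2(M)$ exists and is non-zero for some $t$. It is skew-adjoint. With $u_n=\gamma(t)^*\gamma(t+s/n)\in G$,
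$$\|u_n^n-e^{sx}\|_2\le n\|u_n-e^{sx/n}\|_2\to0.\tag{8.1}$$
So $\mathfrak h=\mathrm{Lie}(G)\cap L^2(M)$ is non-zero.

The exponentials of any non-zero $G$-invariant subspace of $\mathfrak h$ generate a non-trivial normal subgroup, which must be dense. Since $G$ is non-abelian, $\mathfrak h$ is non-abelian. Closed ideals of $\mathfrak h$ are $G$-invariant, so (7.2) shows that $\mathfrak h$ is simple. The action of $G$ on $\mathfrak h$ is faithful, since its kernel is a proper closed normal subgroup.

If $\dim\mathfrak h<\infty$, this action is a continuous bijection of $G$ onto the compact adjoint group of $\mathfrak h$. Its inverse is given near the identity by $\exp\operatorname{ad}x\mapsto e^x$, so it is continuous.

Otherwise Theorem A gives $\mathfrak h\cong\mathfrak{su}(R)$ with $R$ infinite-dimensional. Put $\Gamma=\Gamma(R)$.

### 8.2. A homomorphism $\Gamma\to G$

We use the standard comparison theory of real factors [ARU]. Projections of equal finite trace are equivalent. In type II, projections have subprojections of every smaller trace. The type I$_\infty$ factors are the algebras $\mathcal B(\ell^2_{\mathbb K})$.

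Every $u\in\Gamma$ can be written as
$$u=e^x,\qquad x=-x^*\in R,\qquad|x|\le\tfrac\pi2|u-1|.\tag{8.2}$$
To see this, take the principal logarithm off $\ker(u+1)$, and $\pi$ times a skew-adjoint unitary on that kernel. Such a unitary exists by halving in type II, and trivially for $\mathbb K=\mathbb C,\mathbb H$. For $\mathbb K=\mathbb R$ it exists because the identity component consists of the $u$ with $\dim\ker(u+1)$ even [dlH].

For skew-adjoint $x\in L^2(R)$, let $\iota x\in\mathfrak h$ correspond to the component of $x$ in $\mathfrak{su}(R)$. For $x\in R$, conjugation by $e^x$ corresponds to conjugation by $e^{\iota x}$. Since $G$ acts faithfully on $\mathfrak h$, there is a homomorphism $\rho:\Gamma\to G$ with
$$\rho(e^x)=e^{\iota x},\qquad\iota(uxu^*)=\rho(u)\,\iota(x)\,\rho(u)^*.$$
Its kernel is the centre of $\Gamma$, and its range is dense. By (8.2) it is Lipschitz.

It remains to show that **$\rho(u_n)\to1$ implies $u_n\to1$ modulo the centre.** Then $\rho(\Gamma)$ is isomorphic to the Polish group $P\Gamma(R)$. It is therefore closed, and equals $G$.

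Fix $C>0$. Let $\mathcal K$ be the set of skew-adjoint contractions in $R$ whose support has trace at most $2C$.

**Lemma 8.1.** *The set $\iota(\mathcal K)$ is uniformly square-integrable: for each $\eta>0$ there is $L$ such that every element of $\iota(\mathcal K)$ is within $\|\cdot\|_2$-distance $\eta$ of an operator of norm at most $L$.*

*Proof.* The property holds for $\|\cdot\|_2$-compact sets. It is preserved under taking all unitary conjugates and under taking closed convex hulls.

If $z=j|z|$ is the polar decomposition of $z\in\mathcal K$, then $z=\int_0^1j\,1_{(s,1]}(|z|)\,ds$. So it suffices to show that the skew-adjoint partial isometries $j\in\mathcal K$ are $\Gamma$-conjugate to members of one compact set.

If $R$ is complex, the conjugacy class of $j$ is determined by the traces of its eigenprojections for $\pm i$.

If the centre is $\mathbb R$, the class is determined by the trace of the support. Indeed, in the factor $R+iR$ write $j=i(p-\beta p)$ and $j'=i(p'-\beta p')$, with $p\perp\beta p$ and $p'\perp\beta p'$. If $v$ is a partial isometry from $p$ to $p'$, then $v+\beta(v^*)\in R$ intertwines $j$ and $j'$. It extends to a unitary of a corner of finite trace. For $\mathcal B(\ell^2_{\mathbb R})$, multiply if necessary by a reflection outside this corner to land in $\Gamma$.

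In type I there are thus finitely many classes. In type II, continuous chains of projections give a compact set of representatives. ∎

Let $\rho(u_n)\to1$. The element $u_nzu_n^*-z$ is orthogonal to the centre, so Lemma 8.1 gives
$$\delta_n:=\sup_{z\in\mathcal K}\|u_nzu_n^*-z\|_2=\sup_{z\in\mathcal K}\|[\rho(u_n),\iota z]\|_2\to0.$$

### 8.3. Type II$_1$

Take $2C=\mathrm{Tr}(1)$. By (8.2), $\|vu_nv^*-u_n\|_2\le\pi\delta_n$ for all $v\in U(R)$. The element of least $\|\cdot\|_2$-norm in the closed convex hull of the conjugates of $u_n$ is central, hence a real or complex scalar. It lies within $\pi\delta_n$ of $u_n$. So $u_n\to1$ modulo central unitaries.

### 8.4. Types I$_\infty$ and II$_\infty$

Here $\iota$ is isometric. In type I, let $C$ be the trace of a rank-two projection. In type II, let $C=1$. Write $u=u_n=e^x$ as in (8.2).

Let $q$ be a projection of finite trace commuting with $x$. There are infinitely many mutually orthogonal projections equivalent to $q$ below $1-q$. Since $u-1\in L^2$, we can choose $w\in R$ such that
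$$ww^*=q,\qquad w^*w\perp q,\qquad\|(u-1)w^*w\|_2\text{ is as small as we wish}.\tag{8.3}$$
If $\mathrm{Tr}(q)=C$, then $z=w-w^*\in\mathcal K$. The element $q(uzu^*-z)=uwu^*-w$ is then arbitrarily close to $(u-1)w$. Hence $\|(u-1)q\|_2\le\delta_n$, and by (8.2),
$$\|xq\|_2\le2\delta_n.\tag{8.4}$$

Arrange the spectrum of $|x|$ in decreasing order and cut it into pieces of trace $C$, using the kernel if the support is exhausted. This gives orthogonal projections $q_0,q_1,\dots\in R$ of trace $C$, commuting with $x$, with $x=\sum xq_j$. The operator norms $t_j=\|xq_j\|$ satisfy $Ct_{j+1}^2\le\|xq_j\|_2^2$.

Suppose, for a contradiction, that $\|x\|_2\ge2\epsilon>0$ for infinitely many $n$. For large such $n$, (8.4) lets us choose $m$ with
$$\epsilon^2\le\sum_{j=1}^m\|xq_j\|_2^2\le2\epsilon^2.$$
Then
$$\sum_{j=1}^mt_j^2\le\frac{3\epsilon^2}C,\qquad\max_{1\le j\le m}t_j\le\frac{2\delta_n}{\sqrt C}.\tag{8.5}$$
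Put $q=q_1+\dots+q_m$ and choose $w$ as in (8.3). Define
$$y_j=xq_j-w^*xq_jw,\qquad y=\sum_{j=1}^my_j,\qquad v=e^{\frac\pi2(w-w^*)}.$$

*First, $\rho(e^y)$ is close to $1$.* We have $u=e^{xq}e^{x(1-q)}$. By (8.3), the second factor is arbitrarily close to $1$ on the support $q+w^*w$ of $v-1$. So $uvu^*v^*$ is arbitrarily close to $e^{xq}ve^{-xq}v^*=e^y$. As $\rho$ is Lipschitz, we may choose $w$ so that
$$\|\rho(e^y)-1\|_2\le2\|\rho(u_n)-1\|_2+1/n\to0.\tag{8.6}$$

*Second, $\rho(e^y)$ stays away from $1$.* Conjugation by $e^{\frac\pi2(q_jw-w^*q_j)}\in\Gamma$ changes the sign of $y_j$ and fixes the other summands. The self-adjoint operators $Y_j=-i\,\iota(y_j)$ generate commuting unitary groups. Averaging over all signs therefore gives
$$\tau(\rho(e^y))=\tau\Big(\prod_{j=1}^m\cos Y_j\Big).$$

We have $y_j\in t_j\mathcal K$ and $\sum\tau(Y_j^2)\ge2\epsilon^2$. By Lemma 8.1, fix $L>0$ such that $\tau(|Z|^21_{(L,\infty)}(|Z|))\le C/3$ for all $Z\in\iota(\mathcal K)$. Put
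$$V=\sum_{j=1}^mY_j^2\,1_{[0,Lt_j]}(|Y_j|),\qquad K=3L^2\epsilon^2/C.$$
By (8.5), $0\le V\le K$ and $\tau(V)\ge\epsilon^2$. Also $Lt_j\le1$ for large $n$. We have $|\cos s|\le e^{-s^2/2}$ on $[-1,1]$, and the exponential is convex. Hence
$$\tau(\rho(e^y))\le\tau(e^{-V/2})\le1-(1-e^{-K/2})\,\epsilon^2/K.$$
The right side is less than $1$ and independent of $n$. This contradicts (8.6). So $u_n\to1$, and $G\cong P\Gamma(R)$.

### 8.5. All the listed groups occur

Compact Lie groups embed in matrix unitary groups. Let $R$ be infinite-dimensional.

*Embedding.* If $R$ is finite, let $N$ be the complex factor $R$ or $R+iR$, according to the centre of $R$. Then $u\mapsto u\otimes(u^*)^{\mathrm{op}}$ embeds $P\Gamma(R)$ in $U(N\bar\otimes N^{\mathrm{op}})$.

If $R$ is infinite, the function $\exp(-\|u-1\|_2^2)$ is positive definite and conjugation invariant. Its GNS representation embeds $\Gamma(R)=P\Gamma(R)$ in the unitary group of a tracial von Neumann algebra, as in [AM2].

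In both cases the map is Lipschitz and a homeomorphism onto its image. So the image is closed and contains non-constant Lipschitz paths.

*Simplicity of $\mathfrak{su}(R)$.* Let $\mathfrak k\ne0$ be a closed $\Gamma$-invariant subspace, with orthogonal complement $\mathfrak k'$. For $x\in\mathfrak k$, $y\in\mathfrak k'$ and skew-adjoint $z\in R\cap L^2(R)$, we have $\mathrm{Tr}(z[x,y])=\mathrm{Tr}([z,x]y)=0$. So $[x,y]=0$.

Fix $0\ne x\in\mathfrak k$. The elements $u\in\Gamma$ such that the support of $u-1$ has finite trace less than $\mathrm{Tr}(1)/4$ generate $R$. So $uxu^*-x\in\mathfrak k$ is non-zero for one such $u$. Its support $q$ has finite trace less than $\mathrm{Tr}(1)/2$.

Every $y\in\mathfrak k'$ commutes with all conjugates of $q$, that is, with all projections of trace $\mathrm{Tr}(q)$. These generate $R$, since each projection of smaller trace is the intersection of two of them. Hence $y$ is central, and $\mathfrak k'=0$.

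*Simplicity of $P\Gamma(R)$.* Let $\Lambda\subset\Gamma$ be a closed normal subgroup containing the centre and a non-central element $u$. By the estimate (8.1), the set
$$\{x\in\mathfrak{su}(R):e^{tx}\in\Lambda\text{ for all }t\}$$
is a closed invariant subspace. By the same estimate, it contains the derivatives $uxu^*-x$ of the paths $ue^{tx}u^*e^{-tx}$ in $\Lambda$. It is therefore non-zero, and so it is all of $\mathfrak{su}(R)$. By (8.2), $\Lambda=\Gamma$. This completes the proof of Theorem C. ∎
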